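\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\operatorname{div}}
\newcommand{\les}{\lesssim}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}
\title{Epochs of regularity for compressible Navier--Stokes and nematic liquid crystal flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Leray's structure theorem for the compressible nematic liquid crystal flow on the three dimensional torus, with pressure $a\rho^\gamma$, $\gamma>3$. It includes the compressible Navier--Stokes equations. For arbitrary finite energy data, with the director in an open hemisphere, we construct a global weak solution whose density is bounded and whose velocity is bounded in $H^1$ locally outside a compact set of times. This set has Hausdorff dimension at most $\frac{\gamma+3}{2\gamma}<1$, and the bounds are uniform for large times. The initial density may be unbounded and may vanish. The proof rests on a criterion which bounds the density in terms of the dissipation alone.
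\end{abstract}

\section{Introduction}

A nematic liquid crystal is a fluid whose molecules have a preferred direction at each point. When the fluid is compressible, its state is given by a density $\rho\ge0$, a velocity $u$, and a director $d$ with values in $S^2$. On $\T=\R^3/\mathbb Z^3$ we consider the simplified Ericksen--Leslie system
\begin{align}
\rho_t+\di(\rho u)&=0,\label{e1}\\
(\rho u)_t+\di(\rho u\otimes u)+\nabla p&=\mathcal Lu-\di\mathbb S,\label{e2}\\
d_t+u\cdot\nabla d&=\Delta d+|\nabla d|^2d.\label{e3}
\end{align}
Here $p=a\rho^\gamma$ with $a>0$, and
$$\mathcal Lu=\mu\Delta u+(\mu+\lambda)\nabla\di u,\qquad \mu>0,\quad 2\mu+3\lambda\ge0.$$
The elastic stress is $\mathbb S=(\pa_id\cdot\pa_jd)_{ij}-\frac12|\nabla d|^2\mathbb I_3$, so that $\di\mathbb S=\Delta d\cdot\nabla d$. If $d$ is constant, (\ref{e1})--(\ref{e2}) is the isentropic compressible Navier--Stokes system.

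Strong solutions exist for a short time \cite{HWW1}. Huang, Wang and Wen \cite{HWW2} asked what causes their breakdown. In $\R^3$ and in bounded domains they showed that the solution continues as long as $\|\nabla u+(\nabla u)^t\|_{L^\infty}+\|\nabla d\|^2_{L^\infty}$ is integrable in time. Their work builds on the criteria of Huang--Li--Xin \cite{HLX1,HLX2} and Sun--Wang--Zhang \cite{SWZ} for the Navier--Stokes system. Each of these criteria assumes either a bound on $\rho$, or a bound on $\di u$ in $L^1_tL^\infty_x$, which gives one at once. For some values of $\gamma$ the density does become infinite in finite time \cite{MRRS,CGSS}.

Global weak solutions of the Navier--Stokes system were constructed by Lions \cite{Lions} for $\gamma\ge\frac95$ and by Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} for $\gamma>\frac32$. The recent preprint \cite{HPZ} reaches $\gamma>\frac43$. For (\ref{e1})--(\ref{e3}), weak solutions were obtained under conditions on the range of the initial director by Jiang--Jiang--Wang \cite{JJW}, and by Lin--Lai--Wang \cite{LLW} using \cite{LW}. These theories give the density only a finite power of integrability. For the Navier--Stokes system, weak solutions with bounded density are known for small energy (Hoff \cite{Hoff}) and for short time (Desjardins \cite{Des}, with $\gamma>3$). Both results start from a bounded density.

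Much more is known for incompressible fluids. Leray \cite{Leray} proved that his weak solutions are regular on an open set of times of full measure, which contains all large times. The remaining times form a set of dimension at most $\frac12$; see Scheffer \cite{Sch}. Leray's argument restarts the local theory at a time when $\nabla u\in L^2$. For a compressible fluid this step is not available, because the energy inequality provides no time at which the density is good enough for the local theory. To our knowledge, it has not been known whether large finite energy data admit a weak solution whose density is bounded on even one time interval. The aim of this paper is to prove the structure theorem for $\gamma>3$.

We write $\int f=\int_{\T}f\,dx$, $\|\cdot\|_q=\|\cdot\|_{L^q(\T)}$, and
$$\nu=2\mu+\lambda,\qquad \tau=\Delta d+|\nabla d|^2d,\qquad \mathcal B(u)=\int\mu|\nabla u|^2+(\mu+\lambda)(\di u)^2.$$
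The initial data $(\rho,\rho u,d)|_{t=0}=(\rho_0,\sqrt{\rho_0}\,g_0,d_0)$ satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^\gamma,\quad \int\rho_0>0,\quad g_0\in L^2,\quad g_0=0\text{ on }\{\rho_0=0\},\quad d_0\in H^1(\T,S^2).
\end{equation}
Their energy is $E_0=\int\frac12|g_0|^2+\frac{a\rho_0^\gamma}{\gamma-1}+\frac12|\nabla d_0|^2$.

\begin{definition}
A global finite energy weak solution is a triple with
$$0\le\rho\in C_w([0,\infty);L^\gamma),\qquad u\in L^2_{\rm loc}([0,\infty);H^1),\qquad d\in C_w([0,\infty);H^1(\T,S^2)),$$
and $\rho u\in C_w([0,\infty);L^{\frac{2\gamma}{\gamma+1}})$, which attains the initial data, solves (\ref{e1})--(\ref{e3}) in distributions and (\ref{e1}) in the renormalized sense, and satisfies for a.e.\ $t>0$
$$\int\Big(\frac12\rho|u|^2+\frac p{\gamma-1}+\frac12|\nabla d|^2\Big)(t)+\int_0^t\big(\mathcal B(u)+\|\tau\|_2^2\big)\,ds\le E_0.$$
\end{definition}

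From now on,
$$\gamma>3,\qquad \alpha=\frac{\gamma+3}{2\gamma}\in\Big(\frac12,1\Big).$$

\begin{theorem}\label{main}
Assume (\ref{data}), and that the third component of $d_0$ is at least $\delta_0>0$. Then there are a global finite energy weak solution $(\rho,u,d)$ and a compact set $\Sigma\subset[0,\infty)$, with
$$\mathcal H^{\alpha}(\Sigma)<\infty,$$
such that the following hold.

\noindent{\rm(i)} For every compact interval $I\subset(0,\infty)\setminus\Sigma$,
\begin{gather*}
\rho\in L^\infty(I\times\T),\qquad u\in L^\infty(I;H^1)\cap L^2(I;W^{1,6}),\\
\nu\di u-p,\ \operatorname{curl}u\in L^2(I;H^1),\qquad d\in L^\infty(I;H^2)\cap L^2(I;H^3).
\end{gather*}
{\rm(ii)} There is $T_0<\infty$ such that
$$\|\rho(t)\|_\infty+\|u(t)\|_{H^1}+\|d(t)\|_{H^2}\le C\quad\text{for a.e. }t\ge T_0,$$
where $C$ depends only on $\gamma,a,\mu,\lambda,E_0$ and $\int\rho_0$.

If $d_0$ is constant, so is $d$, and these statements hold for the compressible Navier--Stokes system.
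\end{theorem}

The estimate behind Theorem \ref{main} also gives a criterion for smooth solutions. It contains no hypothesis on the size of the density or on the range of $d$.

\begin{theorem}\label{crit}
Let $(\rho,u,d)$ be a smooth solution on $\T\times[0,T_*)$, $T_*<\infty$, with positive mass. There is $\va_*>0$, depending only on $\gamma,a,\mu,\lambda$, the mass and the initial energy, such that
\begin{equation}\label{cond}
\limsup_{\sigma\downarrow0}\ \sigma^{-\alpha}\int_{T_*-\sigma}^{T_*}\big(\|\nabla u\|_2^2+\|\nabla^2d\|_2^2\big)\,dt<\va_*
\end{equation}
implies
$$\sup_{0\le t<T_*}\big(\|\rho\|_\infty+\|u\|_{H^1}+\|d\|_{H^2}\big)<\infty.$$
In particular, this bound holds if $\|\nabla u\|_2+\|\nabla^2d\|_2\in L^{\frac{4\gamma}{\gamma-3}}(0,T_*)$.
\end{theorem}

\begin{remark}
(a) The Navier--Stokes system is invariant under
$$(\rho,u)\mapsto\big(r^{\frac2{\gamma+1}}\rho,\ r^{\frac{\gamma-1}{\gamma+1}}u\big)\big(rx,\ r^{\frac{2\gamma}{\gamma+1}}t\big),$$
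and so is $\sigma^{-\alpha}\iint|\nabla u|^2$, taken over a time interval of length $\sigma$. Thus $\alpha$ is the exponent predicted by scaling, and $\gamma>3$ is exactly the range where $\alpha<1$. As $\gamma\to\infty$, the exponents $\alpha$ and $\frac{4\gamma}{\gamma-3}$ tend to the incompressible values $\frac12$ and $4$. The range includes the stiff laws used for liquids, such as $\gamma=7$.

(b) We need no restriction on $\lambda/\mu$ beyond the physical one. One does not expect continuity of $\rho$ in (i), since its jumps are carried by the flow \cite{Hoff}.

(c) Theorem \ref{main} concerns the solutions that we construct. We do not prove it for every weak solution, and we do not treat $\gamma\le3$ or physical boundaries.
\end{remark}

The main ideas are as follows.

\noindent(1) The new ingredient is an estimate of the level sets of $p$ by the dissipation. We test (\ref{e2}) with a potential of the set $\{p>K\}$, in the spirit of the pressure estimates of \cite{Lions,FNP}. However, we treat one level at a time, on a time interval and at a length scale adapted to that level. On such an interval the pressure term controls the norm of the large part of $\rho$ in $L^\infty_tL^{\gamma/2}_x$. This controls the inertia precisely when $\gamma/2>3/2$. See Lemma \ref{level}.

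\noindent(2) Iteration over $K$ improves the energy bound $|\{p>K\}|\les K^{-1}$ to a scale invariant bound with a small constant. See Lemma \ref{iter}.

\noindent(3) An $H^1$ estimate of the type used in \cite{Hoff,Des} closes with $\|p\|_2$ in place of $\|\rho\|_\infty$, and it dissipates $\int p^3$. Combined with (2), it gives a bound which is independent of the initial size of $\|p\|_2$. See Lemmas \ref{H1} and \ref{eps}.

\noindent(4) The density is then bounded through the equation for $\nu\log\rho+\Delta^{-1}\di(\rho u)$, an idea from \cite{Lions,Des}. See Lemma \ref{sup}.

\noindent(5) We approximate the system by removing the inertia of the high frequencies. This recalls the nonlinear Galerkin method \cite{MT} and the quasi-stationary models of \cite{Lions}. The approximate solutions are global and smooth, and (1)--(4) apply to them uniformly.

\section{Proof of Theorem \ref{crit}}

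We prove the estimates for a family of systems which contains both (\ref{e1})--(\ref{e3}) and its approximations. Fix an even function $\chi\in C_c^\infty(\R^3;[0,1])$ equal to $1$ near $0$. Let $Q$ be either the identity or the Fourier multiplier $Q_N=\chi(\xi/N)$, $N\ge1$. The operator $\Delta^{-1}$ is taken to annihilate constants. Note that $Q$ is symmetric and preserves means. Uniformly in $N$, it is bounded on every $L^q$, and the kernel of $Q\pa_i\pa_j\Delta^{-1}$ is $O(|x|^{-3})$ away from the origin.

Consider
\begin{equation}\label{sys}
\begin{cases}
\rho_t+\di(\rho u)=0,\\
Q(\rho\dot v+f)=\mathcal Lu-\nabla p,\\
d_t+v\cdot\nabla d=\Delta d+|\nabla d|^2d,
\end{cases}
\qquad
\begin{aligned}
v&=Qu,\\ \dot v&=v_t+u\cdot\nabla v,\\ f&=\di\mathbb S.
\end{aligned}
\end{equation}
Observe that $\rho\dot v=(\rho v)_t+\di(\rho v\otimes u)$. Throughout this section, $(\rho,u,d)$ is a smooth solution of (\ref{sys}) on a closed time interval $I$, with $\rho\ge0$ and $|d|=1$. We assume that, for some $E\ge1$,
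\begin{equation}\label{E}
\int\rho\ge E^{-1},\qquad \mathcal E(t):=\int\frac12\rho|v|^2+\frac p{\gamma-1}+\frac12|\nabla d|^2\le E\quad\text{on }I.
\end{equation}
Constants, including those implicit in $\les$, depend only on $E,\gamma,a,\mu,\lambda,\chi$, unless stated otherwise. Put
\begin{gather*}
\mathcal D=\|\nabla u\|_2^2+\|\Delta d\|_2^2,\qquad h=1+\mathcal D,\qquad Y=h+\|p\|_2^2,\\
Z=\int\rho|\dot v|^2+p^3+|\nabla d_t|^2+|\nabla\Delta d|^2,\\
I(t,J)=I\cap[t-J,t+J],\qquad V(K,t)=|\{x:p(x,t)>K\}|.
\end{gather*}
To a pressure level $K\ge1$ we associate a density $M$ and a length $r$:
\begin{equation}\label{units}
M=K^{\frac1\gamma},\qquad r=K^{-\frac{\gamma+1}{2\gamma}},\qquad\text{so that}\qquad r^3=K^{-1-\alpha},\qquad MKr^2=1.
\end{equation}

\medskip\noindent{\bf Step 1}. We begin with the energy law.

\begin{lemma}
We have
\begin{equation}\label{energy}
\mathcal E'+\mathcal B(u)+\|\tau\|_2^2=0,
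\end{equation}
and
\begin{equation}\label{six}
\|u\|_6+\|v\|_6+\|\nabla d\|_6\les h^{1/2},\qquad \|f\|_{3/2}\les h.
\end{equation}
\end{lemma}

\begin{proof}
Multiply the second equation of (\ref{sys}) by $u$ and the third by $-\tau$, integrate, and add. The terms $\int f\cdot v$ cancel, and (\ref{energy}) follows. The fields $u$ and $v$ have the same mean $\bar u$, and
$$|\bar u|\int\rho\le\int\rho|v|+\|\rho\|_{6/5}\|v-\bar u\|_6\les1+\|\nabla u\|_2.$$
Now (\ref{six}) follows from Sobolev's inequality and $|f|\le|\Delta d||\nabla d|$.
\end{proof}

\medskip\noindent{\bf Step 2}. Next we show that small dissipation makes the level sets of $p$ shrink quickly from one level to the next.

\begin{lemma}\label{level}
There is $c_0\in(0,1)$ with the following property. Let $K\ge1$, $n\ge1$, $0<\eta\le1$, and
$$W=\eta nK^{-1-\alpha},\qquad J=n^{1/2}/K.$$
Let $I'\subset I$ be an interval with $J\le|I'|\le2J$. If
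$$W\le c_0,\qquad \int_{I'}h\le c_0\eta J^\alpha,\qquad V(K,t)\le W\ \text{ on }I',$$
then $V(8K,t)\le W/64$ on $I'$.
\end{lemma}

\begin{proof}
Put $H=J^{-1}\int_{I'}h$. Since $J\ge1/K$, we have $H\le c_0\eta J^{\alpha-1}\le c_0\eta K^2r^3$. Using (\ref{units}), $n\ge1$ and $\alpha<1$, we obtain
\begin{equation}\label{small}
\frac{J^2H}{W}\le c_0,\qquad \frac H{K^2W}\le c_0,\qquad \frac{MH}{KW^{1/3}}\le c_0,\qquad \frac{MW^{1/6}H^{1/2}}{KJ}\le c_0^{1/2}.
\end{equation}
Choose $t'$ in the first third of $I'$ and $t''$ in the last third, with $h(t'),h(t'')\le3H$.

Fix a smooth $\beta:\R\to[0,1]$ with $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[4,\infty)$. Let $b=\beta(p/K)$. Then
\begin{equation}\label{beq}
b_t+\di(bu)=\tilde b\,\di u,\qquad |b|+|\tilde b|\les\mathbf 1_{\{p>K\}}.
\end{equation}
Define the finite number $\theta\ge0$ by
$$\int_{t'}^{t''}\!\!\int pb=\theta KJW.$$
Our goal is to show that $\theta\les c_0^{1/2}$.

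\smallskip\noindent{\it (a) The density on $[t',t'']$.} Let $G(t)=\int(\sqrt p-2\sqrt K)_+$. Since $b=1$ where $p>4K$, the continuity equation gives
$$G\les K^{-1/2}\int pb,\qquad |G'|\les\int_{\{p>4K\}}\sqrt p\,|\di u|\les\Big(\int pb\Big)^{1/2}h^{1/2}.$$
The supremum of $G$ is at most its average plus its variation. Hence, by (\ref{small}),
$$\sup_{[t',t'']}G\les\theta K^{1/2}W+(\theta KJW\cdot JH)^{1/2}\les(1+\theta)K^{1/2}W.$$
As $\int_{\{p>K\}}\sqrt p\le G+2K^{1/2}W$, it follows that on $[t',t'']$
$$\|\rho\mathbf 1_{\{p>K\}}\|_{\gamma/2}\les(1+\theta)^{2/\gamma}MW^{2/\gamma},\qquad \|\rho\mathbf 1_{\{p\le K\}}\|_\infty\les M.$$
Let $\frac1{q_0}=\frac56-\frac2\gamma$. Because $\gamma>3$, we have $\frac65<q_0<6$. By H\"older's inequality and (\ref{six}), if a field $g$ satisfies $\|g\|_q\le\Gamma W^{1/q}$ for $q=\frac65$ and $q=q_0$, then
\begin{equation}\label{pair}
\Big|\int\rho v\cdot g\Big|\les(1+\theta)M\,\Gamma\,W^{5/6}h^{1/2}\quad\text{on }[t',t''].
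\end{equation}

\smallskip\noindent{\it (b) The test function.} For $R\le1$, the kernel of $e^{R^2\Delta}$ on $\T$ is positive, has mass one, and is at most $C_0R^{-3}$. Take $R^3=12C_0W$, which is at most $1$ if $c_0$ is small, and let $\mathcal T=1-e^{R^2\Delta}$. Split $p$ according to $p\le K$, $K<p\le4K$ and $p>4K$. Since $\int b\le W$ and $2K\int b\le\int pb$,
$$\int b\,e^{R^2\Delta}p\le K\int b+\frac{4K}{12}\int b+\frac1{12}\int pb\le\frac34\int pb.$$
Therefore
\begin{equation}\label{coer}
\int p\,\mathcal Tb\ge\frac14\int pb.
\end{equation}
Put $\varphi=Q\mathcal T\nabla\Delta^{-1}b$. From $\mathcal T\nabla\Delta^{-1}=-\int_0^{R^2}\nabla e^{s\Delta}\,ds$ we see that this operator has norm $\les W^{1/3}$ on each $L^q$. Together with the Calder\'on--Zygmund inequality, this gives
\begin{equation}\label{phi}
\|\varphi\|_q\les W^{\frac13+\frac1q},\qquad \|\nabla\varphi\|_q\les W^{\frac1q}\qquad(1<q<\infty).
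\end{equation}
By (\ref{beq}),
$$\varphi_t+u\cdot\nabla\varphi=Q\mathcal T\nabla\Delta^{-1}(\tilde b\di u)-Q\mathcal T\nabla\Delta^{-1}\di(bu)+u\cdot\nabla\varphi.$$
We claim that
\begin{equation}\label{phit}
\|\varphi_t+u\cdot\nabla\varphi\|_q\les W^{\frac1q-\frac16}h^{1/2}\qquad(\tfrac65\le q<6).
\end{equation}
For the last two terms this follows from (\ref{six}), (\ref{phi}) and the Calder\'on--Zygmund inequality. If $q\le2$, the first term is bounded by $CW^{1/3}\|\tilde b\di u\|_q\les W^{\frac1q-\frac16}h^{1/2}$. Its $L^6$ norm is $\les h^{1/2}$ by Sobolev's inequality, and interpolation covers $2<q<6$.

\smallskip\noindent{\it (c) The estimate of $\theta$.} Multiply the momentum equation by the gradient field $\mathcal T\nabla\Delta^{-1}b$, whose divergence is $\mathcal Tb$. We get
$$\int p\,\mathcal Tb=\nu\int\di u\,\mathcal Tb+\frac d{dt}\int\rho v\cdot\varphi-\int\rho v\cdot(\varphi_t+u\cdot\nabla\varphi)+\int f\cdot\varphi.$$
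The first term on the right is $\les(Wh)^{1/2}$. The last is at most $\|f\|_{3/2}\|\varphi\|_3\les W^{2/3}h$. For the other two we apply (\ref{pair}), with $\Gamma=CW^{1/3}$ and $\Gamma=CW^{-1/6}h^{1/2}$ respectively. Integrating over $[t',t'']$ and using (\ref{coer}), we obtain
$$\theta KJW\les J(WH)^{1/2}+(1+\theta)\big(MW^{7/6}H^{1/2}+MW^{2/3}JH\big).$$
By (\ref{small}) this says $\theta\les c_0^{1/2}(1+\theta)$. Hence $\theta\les c_0^{1/2}$ if $c_0$ is small.

\smallskip\noindent{\it (d) From the average to all times.} There is $t_*\in[t',t'']$ with $V(4K,t_*)\les\theta W$. Let $U(t)=\int\beta(p/(2K))^2$, so that $V(8K,t)\le U(t)\le V(4K,t)$. The continuity equation gives $|U'|\les U^{1/2}h^{1/2}$. Thus, for every $t\in I'$,
$$V(8K,t)\les U(t_*)+\Big(\int_{I'}h^{1/2}\Big)^2\les\theta W+J^2H\les c_0^{1/2}W.$$
We finish by choosing $c_0$ small.
\end{proof}

\medskip\noindent{\bf Step 3}. We iterate Lemma \ref{level}, starting from the energy bound.

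\begin{lemma}\label{iter}
For $\eta\in(0,1]$ and $\varrho>0$ there is $K_*=K_*(\eta,\varrho)\ge1$ such that the following holds. If $|I|\ge\varrho$, $t_1\in I$, and
$$\int_{I(t_1,J)}h\le c_0\eta J^\alpha\quad\text{for all }0<J\le\varrho,$$
then
$$V(K,t)\le64\,\eta K^{-1-\alpha}\quad\text{for all }K\ge K_*\text{ and }t\in I(t_1,1/K).$$
\end{lemma}

\begin{proof}
Let $E_1=\gamma E$, so that $V(K,t)\le E_1/K$ on $I$. For $K_0\ge1$ and $j\ge0$ put
$$K_j=8^jK_0,\qquad n_j=\max\big\{1,\ 8^{-j(1-\alpha)}E_1K_0^\alpha/\eta\big\},$$
$$W_j=\eta n_jK_j^{-1-\alpha},\qquad J_j=n_j^{1/2}/K_j.$$
The sequences $W_j$ and $J_j$ decrease, and $W_{j+1}\ge W_j/64$. Moreover $W_0=E_1/K_0$ and $J_0=(E_1/\eta)^{1/2}K_0^{\alpha/2-1}$. Fix $K_0$ so large that $W_0\le c_0$ and $J_0\le\varrho$.

The intervals $I(t_1,J_j)$ are nested and have length between $J_j$ and $2J_j$. Lemma \ref{level} and induction give $V(K_j,t)\le W_j$ on $I(t_1,J_j)$ for all $j$. Let $K_*$ be the first $K_j$ for which $n_j=1$. For $K_*\le K_j\le K<8K_j$ we use $V(K,t)\le V(K_j,t)$ and $1/K\le J_j$.
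\end{proof}

\medskip\noindent{\bf Step 4}. We derive an $H^1$ estimate in which no upper bound for $\rho$ appears. Let
$$k=1+\frac1{1-\alpha}=\frac{3\gamma-3}{\gamma-3}>3,\qquad w=u-\nu^{-1}\nabla\Delta^{-1}p.$$
Then
\begin{equation}\label{weq}
\mathcal Lw=Q(\rho\dot v+f),\qquad \nu\di u=\nu\di w+p-\int p.
\end{equation}

\begin{lemma}\label{H1}
There is a function $y\in C^1(I)$, with $Y\les y\les Y$, such that
\begin{equation}\label{ode}
y'+cZ\le Cy^k.
\end{equation}
\end{lemma}

\begin{proof}
Multiply the first equation of (\ref{weq}) by $u_t=w_t+\nu^{-1}\nabla\Delta^{-1}p_t$ and integrate. This gives
$$\int(\rho\dot v+f)\cdot v_t=-\frac12\frac d{dt}\mathcal B(w)-\int p_t\di w.$$
Insert $v_t=\dot v-u\cdot\nabla v$ in the first term, and use $f=\di\mathbb S$ and $p_t=-\di(pu)-(\gamma-1)p\di u$. We find
\begin{equation}\label{A1}
\frac d{dt}\Big(\frac12\mathcal B(w)-\int\mathbb S:\nabla v\Big)+\frac12\int\rho|\dot v|^2\les I_1+I_2+I_3+I_4,
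\end{equation}
where
\begin{align*}
I_1&=\int\rho|u|^2|\nabla v|^2,& I_2&=\int p|u||\nabla^2w|,\\
I_3&=\int p|\nabla u||\nabla w|,& I_4&=\int|\nabla d||\nabla d_t||\nabla v|.
\end{align*}
Next, $\frac d{dt}\int p^2=-(2\gamma-1)\int p^2\di u$. Hence (\ref{weq}) yields
\begin{equation}\label{A2}
\frac d{dt}\int p^2+c\int p^3\les I_5+Y,\qquad I_5=\int p^2|\nabla w|.
\end{equation}
Expanding $\|\nabla(d_t-\Delta d)\|_2^2$ and using the equation for $d$, we get
\begin{equation}\label{A3}
\frac d{dt}\|\Delta d\|_2^2+\|\nabla d_t\|_2^2+\|\nabla\Delta d\|_2^2\les I_6:=Y\|\nabla v\|_3^2+Y\|\nabla^2d\|_3^2+Y^3.
\end{equation}
Since $|\nabla d|^2=-d\cdot\Delta d$, we have $\|\mathbb S\|_2\les\|\Delta d\|_2$. Also $\|\nabla(u-w)\|_2\les\|p\|_2$. So for a large constant $A$,
$$y=\frac12\mathcal B(w)-\int\mathbb S:\nabla v+A\big(1+\|p\|_2^2+\|\Delta d\|_2^2\big)$$
is comparable to $Y$. Put $z=1+Z/Y^k$. By (\ref{A1})--(\ref{A3}) and Young's inequality, it suffices to show that each $I_j$ is $\les Y^kz^{\omega}$ for some $\omega<1$.

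Fix a time. Let $K=Y^{1/(1-\alpha)}$, and let $M,r$ be as in (\ref{units}). Then
$$Y=K^2r^3,\qquad Y^k=K^3r^3,\qquad Z\le K^3r^3z,\qquad r\le1\le M.$$
We use the normalized norms $[g]_q=r^{-3/q}\|g\|_q$. By the definitions of $Y$ and $Z$,
$$[p]_2+[\nabla w]_2\les K,\qquad [u]_6\les Kr,\qquad [p]_3\le Kz^{\frac13},\qquad [\rho]_{3\gamma}\les Mz^{\frac1{3\gamma}}.$$
Let $\frac1s=\frac12+\frac1{4\gamma}$ and $\frac1{s^*}=\frac16+\frac1{4\gamma}$. We have $\|\nabla^2d\|_3^2\les(YZ)^{1/2}$ and $k>3$. Therefore
\begin{equation}\label{fL2}
\|f\|_2\le\|\Delta d\|_3\|\nabla d\|_6\les Y^{3/4}Z^{1/4}\le(Y^kz)^{1/2}.
\end{equation}
The elliptic estimate for (\ref{weq}) now gives
$$\|\nabla^2w\|_s\les\|\rho\|_{2\gamma}^{1/2}Z^{1/2}+\|f\|_2\les Y^{\frac1{4\gamma}}(Y^kz)^{1/2}.$$
By (\ref{units}) and Sobolev's inequality,
\begin{equation}\label{w2}
[\nabla^2w]_s\les\frac Krz^{1/2},\qquad [\nabla w]_{s^*}\les Kz^{1/2}.
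\end{equation}
Interpolation between $L^2$ and $L^{s^*}$ gives
$$[\nabla w]_3\les Kz^\kappa,\qquad \kappa=\frac\gamma{4\gamma-3}<\frac13.$$
Consequently $[\nabla u]_3+[\nabla v]_3\les Kz^{1/3}$. The Gagliardo--Nirenberg inequality
$$\|u\|_q\les\|u\|_6^{6/q}\|\nabla u\|_3^{1-6/q}+\|u\|_6$$
then gives
$$[u]_q\les Kr\,z^{\frac13-\frac2q}\qquad(6\le q<\infty).$$

Now we apply H\"older's inequality. With $\frac1q=\frac16-\frac1{6\gamma}$,
$$I_1\le r^3[\rho]_{3\gamma}[u]_q^2[\nabla v]_3^2\les MK^4r^5z^{\frac23+\frac1\gamma}=Y^kz^{\frac23+\frac1\gamma}.$$
With $\frac1q=\frac16-\frac1{4\gamma}$,
$$I_2\le r^3[p]_3[u]_q[\nabla^2w]_s\les Y^kz^{\frac56+\frac1{2\gamma}}.$$
Placing all three factors in $L^3$, we get $I_3+I_5\les Y^kz^{\frac23+\kappa}$. Finally, since $Kr^2\le1$,
$$Y\|\nabla v\|_3^2\les YK^2r^2z^{\frac23}\le Y^kz^{\frac23},\qquad Y\|\nabla^2d\|_3^2\les Y^{3/2}Z^{1/2}\le Y^kz^{\frac12}.$$
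Hence $I_6\les Y^kz^{2/3}$ and $I_4\les Z^{1/2}Y^{1/2}\|\nabla v\|_3\les Y^kz^{5/6}$. All these powers of $z$ are less than $1$, because $\gamma>3$.
\end{proof}

\medskip\noindent{\bf Step 5}. We combine Steps 3 and 4. The resulting bound does not depend on $Y(t_1)$.

\begin{lemma}\label{eps}
There is $\va_0>0$, and for each $\varrho>0$ there is $\sigma_*=\sigma_*(\varrho)>0$, such that the following holds. If $|I|\ge\varrho$, $t_1\in I$, and
\begin{equation}\label{morrey}
\int_{I(t_1,J)}h\le\va_0J^\alpha\quad\text{for all }0<J\le\varrho,
\end{equation}
then $Y(t)\les(t-t_1)^{\alpha-1}$ for all $t\in I\cap(t_1,t_1+\sigma_*]$.
\end{lemma}

\begin{proof}
Since $(k-1)(1-\alpha)=1$, integration of (\ref{ode}) gives a constant $\delta>0$ with the following property. If $y(t')\le\delta\sigma^{\alpha-1}$, then on $I'=I\cap[t',t'+2\sigma]$,
\begin{equation}\label{short}
y\le2\delta\sigma^{\alpha-1},\qquad \int_{I'}Z\les\delta\sigma^{\alpha-1}.
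\end{equation}
Call $\sigma>0$ \emph{good} if $y(t')\le\delta\sigma^{\alpha-1}$ for some $t'\in I\cap[t_1,t_1+\sigma]$. All sufficiently small $\sigma$ are good, because $y(t_1)<\infty$. We will show that
\begin{equation}\label{double}
\text{if $\sigma$ is good, $2\sigma\le\sigma_*$ and $t_1+2\sigma\in I$, then $2\sigma$ is good.}
\end{equation}
By induction over the numbers $2^{-j}(t-t_1)$, it follows that $t-t_1$ is good. Then (\ref{short}) proves the lemma.

Let $B\ge1$ and $\eta\in(0,1]$ be constants to be chosen, and set $\va_0=c_0\eta$. Let $K_*$ be given by Lemma \ref{iter}, and require $\sigma_*\le\min\{\varrho,1/K_*\}$. Let $t\in[t_1+\sigma,t_1+2\sigma]$. Lemma \ref{iter} applies at time $t$ to every $K$ between $K_*$ and $\frac1{2\sigma}$. For $K\le K_*$ we use $KV(K,t)\les1$, and for $K\ge\frac1{2\sigma}$ we use the monotonicity of $V$. Thus
$$\int\min\{p,B/\sigma\}^2=2\int_0^{B/\sigma}KV(K,t)\,dK\les K_*+B^2\eta\,\sigma^{\alpha-1}.$$
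Also $p^2\le\min\{p,B/\sigma\}^2+\sigma p^3/B$. Averaging in time and using (\ref{morrey}) and (\ref{short}), we obtain
$$\frac1\sigma\int_{t_1+\sigma}^{t_1+2\sigma}y\,dt\le C\Big(B^2\eta+\frac\delta B+K_*\sigma^{1-\alpha}\Big)\sigma^{\alpha-1}.$$
Choose first $B$ large and then $\eta$ small, both independently of $\varrho$. Then choose $\sigma_*$ small. We can arrange that the right side is at most $\delta(2\sigma)^{\alpha-1}$, which proves (\ref{double}).
\end{proof}

\medskip\noindent{\bf Step 6}. We show that a bound on $Y$ bounds the density after any positive time.

\begin{lemma}\label{sup}
Suppose that $Y\le\Lambda$ on $[t',t'']\subset I$, where $t''-t'\le1$. Then
$$\int_{t'}^{t''}Z\le C(\Lambda),\qquad \|p(t)\|_\infty\le\frac{C(\Lambda)}{t-t'}\quad(t'<t\le t'').$$
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\Lambda$. The first bound follows from (\ref{ode}). Let $\Phi=Q\Delta^{-1}\di(\rho v)$. Since $\frac1{2\gamma}+\frac16<\frac13$,
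$$\|\Phi\|_\infty\les\|\rho\|_{2\gamma}\|v\|_6\les1.$$
Put $\mathcal R_{ij}=Q\pa_i\pa_j\Delta^{-1}$. Applying $\Delta^{-1}\di$ to the first equation of (\ref{weq}) gives
$$\nu\di w=\Phi_t+\mathcal R_{ij}(\rho v_iu_j)+Q\Delta^{-1}\di f.$$
Hence, where $\rho>0$,
\begin{equation}\label{log}
(\pa_t+u\cdot\nabla)(\nu\log\rho+\Phi)=-p+\int p+\mathcal C-Q\Delta^{-1}\di f,
\end{equation}
with the commutator $\mathcal C=u_j\mathcal R_{ij}(\rho v_i)-\mathcal R_{ij}(\rho v_iu_j)$.

Let $K(t)=\max_xp\,e^{\gamma\Phi/\nu}$. This is a positive Lipschitz function, comparable to $\|p(t)\|_\infty$. Put $X=1+K+Z$, and fix $q\in(3,4)$ with $2-\frac4q+\frac1\gamma<1$. This is possible since $\gamma>3$.

We have $s^*>4$, so (\ref{w2}) gives $\|\nabla w\|_4\les X^{1/2}$. Interpolating with $\|\nabla w\|_2\les1$, we get $\|\nabla w\|_q\les X^{1-2/q}$. Also $\|p\|_q^q\les K^{q-3}Z\le X^{q-2}$. Therefore
$$\|u\|_{C^{1-3/q}}\les\|u\|_{W^{1,q}}\les X^{1-\frac2q},\qquad \|\rho v\|_\infty\les X^{\frac1\gamma+1-\frac2q}.$$
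The bound on the kernel of $\mathcal R_{ij}$ yields
$$\|\mathcal C\|_\infty\les\|u\|_{C^{1-3/q}}\|\rho v\|_\infty\les X^{2-\frac4q+\frac1\gamma}.$$
Moreover $\|Q\Delta^{-1}\di f\|_\infty\les\|f\|_4\le\|\Delta d\|_6\|\nabla d\|_{12}\les1+Z$.

Evaluate (\ref{log}) at a point where the maximum defining $K(t)$ is attained, and use Young's inequality. For a.e.\ $t$ we obtain
$$(\log K)'\le-cK+C(1+Z),\qquad\text{that is,}\qquad \Big(\frac1K\Big)'\ge c-C(1+Z)\frac1K.$$
Since $\int Z\,dt\le C$, Gronwall's inequality gives $1/K(t)\ge c(t-t')$.
\end{proof}

\medskip\noindent{\bf Step 7}. Completion of the proof of Theorem \ref{crit}. The following form of our estimate involves only time scales bounded away from zero. For this reason it is stable under limits.

\begin{proposition}\label{reg}
There are $\va_1,\varrho_1>0$ with the following property. For each $\varrho\in(0,\varrho_1]$ there are $\sigma=\sigma(\varrho)\in(0,\varrho/5]$ and $\Lambda=\Lambda(\varrho)$ such that, if $[t_0-\varrho,t_0]\subset I$ and
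\begin{equation}\label{hyp}
\int_{I(t_0,J)}\mathcal D\le\va_1J^\alpha\quad\text{for all }\sigma\le J\le5\varrho,
\end{equation}
then
$$\sup_{I(t_0,\sigma)}\big(Y+\|\rho\|_\infty\big)+\int_{I(t_0,\sigma)}Z\le\Lambda.$$
\end{proposition}

\begin{proof}
Given $\va_1$, choose $\varrho_1\le1$ so that $2J\le\va_1J^\alpha$ for $J\le5\varrho_1$. Then (\ref{hyp}) holds with $h$ in place of $\mathcal D$ and $2\va_1$ in place of $\va_1$. Let $\sigma=\frac15\min\{\varrho,\sigma_*(\varrho)\}$.

Apply the weak type inequality for the Hardy--Littlewood maximal function to $h\mathbf 1_{I(t_0,5\sigma)}$. It gives $t_1\in[t_0-4\sigma,t_0-3\sigma]$ such that
$$\int_{I(t_1,J)}h\les\va_1\sigma^{\alpha-1}J\le\va_1J^\alpha\qquad(0<J\le\sigma).$$
For $\sigma\le J\le\varrho$ we have $I(t_1,J)\subset I(t_0,5J)$, so again $\int_{I(t_1,J)}h\les\va_1J^\alpha$. Thus (\ref{morrey}) holds if $\va_1$ is a small multiple of $\va_0$. Lemma \ref{eps} gives $Y\les\sigma^{\alpha-1}$ on $I\cap[t_0-2\sigma,t_0+\sigma]$, and Lemma \ref{sup} gives the remaining bounds.
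\end{proof}

Now let $Q$ be the identity. By (\ref{energy}) and conservation of mass, (\ref{E}) holds on $[0,T_*)$, with $E$ determined by the initial mass and energy. Set $\va_*=\va_1/2$. By (\ref{cond}), there is $\varrho\le\min\{\varrho_1,T_*/10\}$ such that
$$\int_{T_*-J}^{T_*}\mathcal D\le\va_*J^\alpha\quad\text{for all }J\le10\varrho.$$
Let $t_0\in(T_*-\sigma(\varrho),T_*)$ and $I=[0,t_0]$. For $J\ge\sigma(\varrho)$ we have $I(t_0,J)\subset(T_*-2J,T_*)$, so (\ref{hyp}) holds. Hence $Y(t_0)+\|\rho(t_0)\|_\infty\le\Lambda(\varrho)$ for all such $t_0$. With (\ref{six}), this is the asserted bound. The last statement of the theorem follows from H\"older's inequality in time, since $\frac2{1-\alpha}=\frac{4\gamma}{\gamma-3}$. \qed

\section{Proof of Theorem \ref{main}}

We denote the third component of $d$ by $d_3$. Let $X_N$ be the space of real trigonometric polynomials with frequencies in $\{\xi:\chi(\xi/N)\ne0\}$, and let $\Pi_N$ be the orthogonal projection onto it. Both are applied componentwise to vector fields. The operator $Q_N$ is invertible on $X_N$, and $Q_N(1-\Pi_N)=0$.

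\medskip\noindent{\bf Step 1}. We construct the approximate solutions.

\begin{lemma}\label{approx}
Let $Q=Q_N$. For smooth data with $\rho(0)>0$, $v(0)\in X_N$, $|d(0)|=1$ and $d_3(0)\ge\delta_0$, the system (\ref{sys}) has a smooth solution on $[0,\infty)$ with $\rho>0$, $|d|=1$ and $d_3\ge\delta_0$.
\end{lemma}

\begin{proof}
Take $\rho$, $v(t)\in X_N$ and $d$ as the unknowns, and define
\begin{equation}\label{udef}
u=Q^{-1}v+\nu^{-1}(1-\Pi_N)\nabla\Delta^{-1}p.
\end{equation}
Then $Qu=v$ and $(1-\Pi_N)(\mathcal Lu-\nabla p)=0$. So the momentum equation in (\ref{sys}) is equivalent to
$$\Pi_N(\rho v_t)=-\Pi_N(\rho u\cdot\nabla v+f)+Q^{-1}\Pi_N(\mathcal Lu-\nabla p).$$
This is an ordinary differential equation in $X_N$, whose mass matrix is positive definite while $\rho>0$. It is coupled to a transport equation for $\rho$, with a velocity one derivative smoother than $\rho$, and to a semilinear heat equation for $d$. Picard iteration in $H^m$, $m\ge3$, gives a local smooth solution. The maximum principle preserves $|d|=1$.

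It remains to bound the solution on a finite interval of existence. Constants may now depend on $N$ and on the interval. By (\ref{energy}), $\|p\|_1$ is bounded and $\nabla u\in L^2_tL^2_x$. From (\ref{udef}),
$$(\pa_t+u\cdot\nabla)\log\rho=-\di\Pi_Nu-\nu^{-1}(p-\Pi_Np).$$
Here $\di\Pi_Nu\in L^2_tL^\infty_x$, and $\Pi_Np$ is bounded. Thus $\rho$ is bounded above, and then bounded below by a positive constant. The energy bound now controls $v$ in every $C^m$ norm. From (\ref{udef}) and the logarithmic inequality for singular integrals, we get
$$\|\nabla u\|_\infty\le C\log(e+\|\rho\|_{H^m}),\qquad \|\nabla u\|_{H^m}\le C(1+\|\rho\|_{H^m}).$$
The usual estimate
$$\frac d{dt}\|\rho\|_{H^m}\le C\big(\|\nabla u\|_\infty\|\rho\|_{H^m}+\|\rho\|_\infty\|\nabla u\|_{H^m}\big)$$
then bounds $\|\rho\|_{H^m}$.

Let $\mathcal P=\pa_t+v\cdot\nabla-\Delta$ and $g=|\nabla d|$. We have $\mathcal Pd_3=g^2d_3$, so $d_3\ge\delta_0$. Where $g>0$, we have $\mathcal Pg\le g^3+|\nabla v|g$. Hence $\zeta=g/d_3$ satisfies
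$$\mathcal P\zeta\le2\nabla\log d_3\cdot\nabla\zeta+|\nabla v|\zeta$$
there. The maximum principle bounds $\nabla d$, and parabolic regularity bounds the higher derivatives of $d$. So the solution is global.
\end{proof}

Choose smooth positive densities converging to $\rho_0$ in $L^\gamma$. Mollify $d_0$ and divide by the length of the result. This gives smooth maps into $S^2$, with third component at least $\delta_0$, which converge to $d_0$ in $H^1$. By a diagonal argument we obtain, along a sequence $N\to\infty$, data as in Lemma \ref{approx} such that
$$\rho_N(0)\to\rho_0\ \text{ in }L^\gamma,\qquad \sqrt{\rho_N(0)}\,v_N(0)\to g_0\ \text{ in }L^2,\qquad d_N(0)\to d_0\ \text{ in }H^1.$$
Let $(\rho_N,u_N,d_N)$ be the corresponding solutions. For large $N$ they satisfy (\ref{E}) on $[0,\infty)$, with $E$ depending only on $E_0$ and $\int\rho_0$.

\medskip\noindent{\bf Step 2}. We bound $\int_0^\infty\mathcal D_N\,dt$. This is the only uniform estimate that uses the hemisphere condition. The argument is the combination of stability and Bochner's identity used by Schoen--Uhlenbeck \cite{SU}. Lei--Li--Zhang \cite{LLZ} proved an inequality of this type in the plane.

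\begin{lemma}
If $d\in C^\infty(\T,S^2)$ and $d_3\ge\delta_0$, then $\|\Delta d\|_2\le C\delta_0^{-1}\|\tau\|_2$.
\end{lemma}

\begin{proof}
Put $e=|\nabla d|^2$. Multiply $\Delta d_3+e\,d_3=\tau_3$ by $e/d_3$ and integrate. This gives
$$\int e^2=\int\frac{\tau_3e}{d_3}+\int\Big(\frac{\nabla e\cdot\nabla d_3}{d_3}-e\frac{|\nabla d_3|^2}{d_3^2}\Big)\le\delta_0^{-1}\|\tau\|_2\|e\|_2+\int_{\{e>0\}}\frac{|\nabla e|^2}{4e}.$$
Only the part of $\nabla^2d$ tangent to $S^2$ contributes to $\nabla e$. The normal part has squared length $\sum_{i,j}(\pa_id\cdot\pa_jd)^2\ge e^2/3$. Hence
$$\frac{|\nabla e|^2}{4e}\le|\nabla^2d|^2-\frac{e^2}3.$$
Since $\int|\nabla^2d|^2=\|\Delta d\|_2^2=\|\tau\|_2^2+\|e\|_2^2$, we conclude that
$$\tfrac13\|e\|_2^2\le\|\tau\|_2^2+\delta_0^{-1}\|\tau\|_2\|e\|_2.$$
The lemma follows.
\end{proof}

By this lemma and (\ref{energy}), $\int_0^\infty\mathcal D_N\,dt\les\delta_0^{-2}$. After passing to a subsequence, $\mathcal D_N\,dt$ converges weakly to a finite Radon measure $\vartheta$ on $[0,\infty)$.

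\medskip\noindent{\bf Step 3}. We identify the set $\Sigma$. Call $t_0>0$ \emph{regular} if it has a neighborhood $\mathcal U$ such that
\begin{equation}\label{regular}
\limsup_{N\to\infty}\Big[\sup_{\mathcal U}\big(Y_N+\|\rho_N\|_\infty\big)+\int_{\mathcal U}Z_N\Big]<\infty.
\end{equation}
Let $\Sigma$ be the complement of the regular times in $[0,\infty)$. It is closed.

Suppose that for some $\varrho\le\min\{\varrho_1,t_0\}$,
\begin{equation}\label{meas}
\vartheta([t_0-J,t_0+J])\le\frac{\va_1}4J^\alpha\quad\text{for all }\sigma(\varrho)\le J\le10\varrho.
\end{equation}
Only finitely many of the numbers $2^i\sigma(\varrho)$, $i\ge0$, lie in this range. For these values of $J$ and all large $N$, weak convergence gives $\int_{|t-t_0|\le J}\mathcal D_N\le\frac{\va_1}2J^\alpha$. Hence (\ref{hyp}) holds for all large $N$. By Proposition \ref{reg}, $t_0$ is regular, with the bound $\Lambda(\varrho)$ on $[t_0-\sigma(\varrho),t_0+\sigma(\varrho)]$. It follows that
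$$\Sigma\subset\{0\}\cup\Big\{t>0:\ \limsup_{J\downarrow0}J^{-\alpha}\vartheta([t-J,t+J])\ge\frac{\va_1}4\Big\}.$$
Vitali's covering lemma gives
$$\mathcal H^\alpha(\Sigma)\les\vartheta([0,\infty))<\infty.$$
In particular, $\Sigma$ has Lebesgue measure zero.

Since $\vartheta$ is finite, there is $T_0\ge10\varrho_1$ with $\vartheta([T_0-10\varrho_1,\infty))\le\frac{\va_1}4\sigma(\varrho_1)^\alpha$. Then (\ref{meas}) holds with $\varrho=\varrho_1$ for every $t_0\ge T_0$. Thus $\Sigma$ is compact, and the bound $\Lambda(\varrho_1)$ holds near every $t_0\ge T_0$.

Let $I$ be a compact interval of regular times. For large $N$, (\ref{regular}), (\ref{weq}) and (\ref{fL2}) bound $\nabla w_N$ in $L^2(I;H^1)$. Consequently
\begin{equation}\label{flux}
F_N=\nu\di u_N-p_N\ \text{ and }\ \operatorname{curl}u_N\ \text{ are bounded in }L^2(I;H^1),
\end{equation}
and $\nabla u_N$ is bounded in $L^2(I;L^6)$.

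\medskip\noindent{\bf Step 4}. We pass to the limit on each interval $[0,T]$, along a diagonal subsequence.

The energy bound and the continuity equation give $\rho_N\to\rho$ in $C_w([0,T];L^\gamma)$, and hence in $C([0,T];H^{-1})$. By (\ref{six}), $u_N$ and $v_N=Q_Nu_N$ converge weakly in $L^2(0,T;H^1)$ to the same limit $u$. Therefore $\rho_Nu_N$ and $\rho_Nv_N$ converge to $\rho u$ in distributions.

For a fixed frequency $\xi$ we have $\chi(\xi/N)=1$ when $N$ is large. The momentum equation thus shows that each Fourier coefficient of $\rho_Nv_N$ is equicontinuous in time. It follows that $\rho_Nv_N\to\rho u$ in $C_w([0,T];L^{\frac{2\gamma}{\gamma+1}})$ and in $C([0,T];H^{-1})$. Hence $\rho_Nv_N\otimes u_N\to\rho u\otimes u$ in distributions.

By Step 2, $d_N$ is bounded in $L^\infty_tH^1_x\cap L^2_tH^2_x$, and $\pa_td_N$ is bounded in $L^2_tL^{3/2}_x$. The Aubin--Lions lemma gives $d_N\to d$ in $L^2_tH^1_x\cap C_tL^2_x$. This suffices to pass to the limit in (\ref{e3}) and in $\mathbb S$.

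For the strong convergence of the density we follow Lions \cite{Lions}. A bar denotes a weak limit. On a compact interval of regular times, $\rho_N$ is uniformly bounded for large $N$. There, (\ref{flux}) and the convergence of $\rho_N$ in $C_tH^{-1}_x$ give $\overline{\rho F}=\rho\overline F$. Since $p$ is increasing in $\rho$, this implies
\begin{equation}\label{mono}
\nu\big(\overline{\rho\di u}-\rho\di u\big)=\overline{\rho p}-\rho\,\overline p\ge0.
\end{equation}
The sequence $\rho_N\di u_N$ is bounded in $L^2_tL^{6/5}_x$, so its weak limit is a function. As $\Sigma$ is a null set, the left side of (\ref{mono}) is nonnegative a.e.\ in $\T\times(0,T)$.

Since $\rho\in L^\infty_tL^2_x$ and $u\in L^2_tH^1_x$, the limit $\rho$ is a renormalized solution of (\ref{e1}) by DiPerna--Lions \cite{DL}. Comparing the equations for $\rho_N\log\rho_N$ and $\rho\log\rho$, we obtain for a.e.\ $t$
$$\int\big(\overline{\rho\log\rho}-\rho\log\rho\big)(t)=-\int_0^t\!\!\int\big(\overline{\rho\di u}-\rho\di u\big)\le0.$$
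By strict convexity, $\rho_N\to\rho$ in $L^1(\T\times(0,T))$, and a.e.\ along a subsequence.

The pressures $p_N$ are bounded in $L^\infty_tL^1_x$. They are also uniformly bounded for large $N$ outside a set of times of arbitrarily small measure. Hence $p_N\to a\rho^\gamma$ in $L^1(\T\times(0,T))$. Testing with trigonometric polynomials in $x$, we can now pass to the limit in the momentum equation, and we obtain (\ref{e2}).

\medskip\noindent{\bf Step 5}. Completion of the proof of Theorem \ref{main}. The convergences of Step 4 show that the initial data are attained. They also give $\sqrt{\rho_N}\,v_N\rightharpoonup\sqrt\rho\,u$ and $\tau_N\rightharpoonup\tau$ in $L^2(\T\times(0,T))$. The energy inequality follows from (\ref{energy}) by lower semicontinuity. So $(\rho,u,d)$ is a global finite energy weak solution.

The bounds of Step 3 are preserved under weak limits. Together with (\ref{six}), they give (i) and (ii). If $d_0$ is constant, then every $d_N$ is constant, and $(\rho,u)$ solves the compressible Navier--Stokes system. \qed

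\end{document}
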